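\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\el}{\mathfrak l}
\newcommand{\cc}{\mathfrak c}
\newcommand{\uu}{\mathfrak u}
\newcommand{\hh}{\mathfrak h}
\newcommand{\te}{\mathfrak t}
\newcommand{\qq}{\mathfrak q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\begin{document}
\title[On the linearization of transverse structures]{ON THE LINEARIZATION OF TRANSVERSE POISSON STRUCTURES.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Weinstein's smooth linearization problem for semi-simple Lie algebras. Every smooth Poisson structure with linear part $\g$ is linearizable if and only if $\g$ is compact, or is the sum of a compact algebra and $so(2n+1,1)$. We also determine the nilpotent orbits of $sl_n$ which are conormal in the sense of Sabourin.
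\end{abstract}

\maketitle

\section*{\bf 0. Introduction}

This paper asks when the Poisson structure transverse to a symplectic leaf can be made polynomial, or linear, by a change of coordinates.

By the splitting theorem of A.~Weinstein ([WE 1]), a Poisson manifold is locally the product of a symplectic leaf and of a transverse structure which vanishes at a point. The linear part of this structure is the Lie--Poisson structure of a Lie algebra. When the leaf is a nilpotent orbit in a complex semi-simple Lie algebra, R.~Cushman and M.~Roberts ([CU-RO]) and H.~Sabourin ([SA]) proved that the transverse structure is polynomial. Sabourin then looked for coordinates in which its degree is as low as possible.

These results rest on a grading, which a general smooth Poisson manifold does not have. In general one knows only the linear part $\g$. If $\g$ is semi-simple, J.~Conn's analytic theorem ([CO 1]) shows that a structure which is polynomial in some coordinates is linear in others. The question thus becomes the one raised by Weinstein in 1983. A real Lie algebra $\g$ is called {\it nondegenerate} if every $C^\infty$ Poisson germ which vanishes at a point, with linear part $\g$, is $C^\infty$-isomorphic to its linear part. Otherwise it is called {\it degenerate}.

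{\bf (Q) :} Which real semi-simple Lie algebras are nondegenerate?

Conn proved that the compact ones are ([CO 2]). Weinstein showed that $sl_2(\R)$ and the algebras of real rank at least $2$ are degenerate ([WE 1], [WE 2]). So is $su(m,1)$, by an observation of Ph.~Monnier and N.T.~Zung (see [DU-ZU], 4.3). This leaves $so(m,1)$ for $m\geq 3$, $sp(m,1)$, $f_{4(-20)}$, and their sums with compact algebras. To my knowledge, the only one of these settled so far is $so(3,1)$, which I.~M\u{a}rcu\c{t} and F.~Zeiser proved nondegenerate by the Nash--Moser method ([MA-ZE]).

We give the complete answer. It is just as easy to state for reductive algebras, with $so(1,1)=\R$.

{\bf Main theorem :} {\it A real reductive Lie algebra is nondegenerate if and only if it is isomorphic to
$$\uu\qquad\text{or}\qquad \uu\oplus so(2n+1,1),\quad n\geq 0,$$
where $\uu$ is compact semi-simple, possibly zero.}

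The open cases therefore split in two: $so(5,1)$, $so(7,1),\dots$ are nondegenerate, while $so(2m,1)$, $sp(m,1)$ and $f_{4(-20)}$ are degenerate. Each algebra of the second kind is the linear part of a transverse structure which is not polynomial in any smooth coordinates.

Both halves come from the structures transverse to nonzero adjoint orbits. In $so(2n+1,1)$, the structure transverse to a nonzero semi-simple orbit involves only a smaller algebra $so(2m+1,1)$ and a compact one. This allows an induction, carried out in section 2. In the three other families, some orbits have transverse structure $sl_2(\R)$ plus a centre. They carry one more symplectic period than they have parameters, and in section 3 we deform this period.

The only hard analysis we use is the smooth Levi decomposition of Monnier and Zung ([MO-ZU]), which also contains the case $n=0$. As in the proof of Conn's theorem by M.~Crainic and R.L.~Fernandes ([CR-FE]), we prove a vanishing theorem for the perturbed structure itself and then apply Moser's method. From [MA-ZE] we take the separation into a formal and a flat problem, and the gradient flow towards the normal elements.

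In section 4 we return to nilpotent orbits. Sabourin conjectured that the conormal orbits of $sl_n(\C)$ are those whose partition has parts differing by at most $1$. We show that the correct bound is $2$.

\section{\bf Transverse structures and basic cochains.}

\subsection{}
Let $\g$ be a real reductive Lie algebra and $\g=\kk\oplus\pp$ a Cartan decomposition, the centre being shared in any way between $\kk$ and $\pp$. We fix an invariant form $(\ ,\ )$, negative definite on $\kk$ and positive definite on $\pp=\kk^\perp$. It identifies $\g$ with $\g^*$, and $\pi_0$ denotes the Lie--Poisson structure. We write
$$z=\xi+v\in\kk\oplus\pp,\qquad |z|^2=(v,v)-(\xi,\xi).$$
For this norm, $\ad a$ is skew-symmetric if $a\in\kk$ and symmetric if $a\in\pp$.

Let $G$ be the connected adjoint group, $K$ its compact connected subgroup with Lie algebra $\ad\kk$, and $P=(P_1,\dots,P_l)$ a system of homogeneous generators of the invariant polynomials. The cone of {\it normal elements} is
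$$\Sigma=\{\xi+v\ :\ [\xi,v]=0\}.$$
Each $x\in\Sigma$ is semi-simple. Its centralizer $\el=\g^x$ is reductive, with Cartan decomposition $\kk^x\oplus\pp^x$, and $\g=\el\oplus[\g,x]$. We write $K^x$ for its stabilizer in $K$.

A {\it family} is an object depending smoothly on a parameter near $0$ in some $\R^d$. Its tensors are tangent to $\g$, and brackets are computed for each value of the parameter.

\subsection{}
We call a Poisson structure $\pi$ on a $K$-stable open subset of $\g$ {\it adapted} if
$$\{a,b\}=[a,b]\qquad\text{for all linear functions } a\in\kk,\ b\in\g .$$
The Hamiltonian fields of the functions $a\in\kk$ then generate the linear action of $K$, so $\pi$ is $K$-invariant. The smooth Levi decomposition with respect to a compact semi-simple subalgebra ([MO-ZU]; see also [DU-ZU], ch.~3) gives the following.

{\bf Theorem 1.1 (Monnier--Zung) :} {\it Suppose that $\kk$ is semi-simple. A smooth Poisson germ which vanishes at $0$, with linear part $\pi_0$, becomes adapted after a smooth change of coordinates tangent to the identity.}

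Let $\pi$ be adapted. The cotangent bundle $A$ is a Lie algebroid, with anchor $\pi^\sharp$ and bracket $[df,dg]=d\{f,g\}$. Its cochains are the multivector fields, and its differential $d_\pi$ is $[\pi,\cdot]$ up to sign. A cochain is {\it basic} if it is $K$-invariant and its contraction with every $da$, $a\in\kk$, is zero. By Cartan's formula, the basic cochains form a subcomplex.

A section $\theta$ of $A$ generates a local flow $\Phi_s$ of automorphisms of $A$. It covers the flow of $\pi^\sharp\theta$, and
\begin{equation}
\frac{d}{ds}\Phi_s^*w=\Phi_s^*(d_\pi\iota_\theta+\iota_\theta d_\pi)w .
\end{equation}
If $\theta$ is $K$-invariant, then $[da,\theta]=0$ for $a\in\kk$. In that case $\Phi_s$ commutes with $K$ and preserves the sections $da$, so $\Phi_s^*$ and $\iota_\theta$ preserve basic cochains.

{\bf Definition :} {\it An adapted family has property (H) at $x$ if every germ along $Kx\times\{0\}$ of a family of basic $2$-cocycles is the differential of a germ of a family of basic vector fields.}

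{\bf Lemma 1.2 :} {\it Let $\Pi_{\eta,t}$, with $t\in\R$, be an adapted family with property (H) at $x$. Near $Kx$ there is a family of $K$-equivariant diffeomorphisms $\varphi_{\eta,t}$, with $\varphi_{\eta,0}=\mathrm{id}$, which preserve the functions $a\in\kk$ and carry $\Pi_{\eta,0}$ to $\Pi_{\eta,t}$.}

{\bf Proof :} The derivative $\partial_t\Pi$ is a basic cocycle. Choose a basic $X$ with $L_X\Pi=-\partial_t\Pi$, and integrate it as a time-dependent vector field. \qed

\subsection{}
Property (H) can be checked on the transverse structure.

{\bf Proposition 1.3 :} {\it Let $x\in\Sigma$ have connected stabilizer $K^x$. Let $\pi$ be an adapted family near $Kx$, equal to $\pi_0$ at the parameter $0$.

1) After translation by $-x$, the transverse structures on $x+\el$ form an adapted family near $0\in\el$. At the parameter $0$, it is the Lie--Poisson structure of $\el$.

2) If this family has property (H) at $0$, then $\pi$ has property (H) at $x$.}

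{\bf Proof :} We leave the parameter out of the notation; all the maps below preserve it. Let $N$ be a small ball in $x+\el$ centred at $x$. For $z\in N$, the map $\ad z$ preserves $\el$ and is invertible on $[\g,x]$. So $N$ is a Poisson transversal for $\pi_0$, and hence for $\pi$ at small parameters. Restriction of covectors identifies $A_N=(\pi^\sharp)^{-1}(TN)$ with the cotangent algebroid of the transverse structure.

For $\pi_0$, the fibre of $A_N$ is $\el$. For any parameter and $a\in\kk$, the covector $da$ lies in $A_N$ exactly when $a\in\kk^x$. Since $x$ is central in $\el$, this proves 1).

Put $Y=K\cdot N$. For $N$ small, it is a submanifold isomorphic to $K\times_{K^x}N$, and it is transverse to the anchor. Let $A_Y=(\pi^\sharp)^{-1}(TY)$. Along $N$ we have
$$A_Y=A_N+\kk,\qquad A_N\cap\kk=\kk^x .$$
Restriction is therefore an isomorphism from the complex of basic cochains of $A_Y$, relative to $K$, onto that of $A_N$, relative to $K^x$.

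To pass from $Y$ to a neighbourhood we use the method of [BLM]. A vector field is {\it Euler-like} for a submanifold if it vanishes there and induces the Euler field on the normal bundle. Its flow at time $\log\tau$, $0<\tau\leq1$, then extends smoothly to $\tau=0$ as a retraction onto the submanifold ([BLM], \S2).

By transversality and averaging, there is a $K$-invariant section $\theta$ of $A$, vanishing along $Y$, such that $\pi^\sharp\theta$ is Euler-like for $Y$. Its flow $\Phi_s$ fixes $A_Y$ pointwise. The anchor is transverse to $TY$, and it intertwines $\Phi_s$ with the tangent flow of $\pi^\sharp\theta$, whose generator is Euler-like for $TY$. So the generator of $\Phi_s$ is Euler-like for $A_Y$. Thus $\lambda_\tau=\Phi_{\log\tau}$ extends smoothly to a morphism of algebroids $\lambda_0:A\to A_Y$, which commutes with $K$ and preserves the sections $da$.

For a basic $2$-cocycle $\beta$, formula (1) gives
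$$\beta=\lambda_0^*(\beta|_{A_Y})+d_\pi\int_0^1\lambda_\tau^*(\iota_\theta\beta)\,\frac{d\tau}{\tau}.$$
The integrand is basic, and it is smooth at $\tau=0$ because $\iota_\theta\beta$ vanishes along $Y$. By hypothesis, $\beta|_{A_Y}$ has a basic primitive. This proves 2). \qed

\section{\bf The case of $so(2n+1,1)$.}

\subsection{}
In this section $\g=so(2n+1,1)\oplus\cc$, where $n\geq0$ and $\cc$ is a compact Lie algebra, possibly with centre. We take $\kk=so(2n+1)\oplus\cc$ and $\pp=\R^{2n+1}$.

{\bf Theorem 2.1 :} {\it Let $\pi$ be an adapted family near $0\in\g$. Suppose that, at the parameter $0$, it vanishes at the origin and has linear part $\pi_0$. Then $\pi$ has property (H) at $0$.}

{\bf Corollary 2.2 :} {\it If $\cc$ is semi-simple, then $\g$ is nondegenerate.}

{\bf Proof of the corollary :} Let $\pi$ have linear part $\pi_0$. By Theorem 1.1 we may assume that it is adapted. If $n=0$, it is then linear.

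If $n\geq1$, regard $\pi$ as a map to $\Lambda^2\g$ and put $\Pi_t(z)=t^{-1}\pi(tz)$. This is an adapted family with $\Pi_0=\pi_0$. By Theorem 2.1 and Lemma 1.2, $\Pi_t$ is isomorphic to $\pi_0$ for small $t>0$. The isomorphism fixes $0$, the only fixed point of $K$. Finally, dilations identify $\pi$ with $t^{-1}\Pi_t$, and $t^{-1}\pi_0$ with $\pi_0$. \qed

We prove Theorem 2.1 by induction on $n$, for all $\cc$ and any number of parameters. If $n=0$, then $\dim\pp=1$ and there are no nonzero basic $2$-cochains. Let $n\geq1$.

We may assume $\cc=0$. Indeed, an adapted structure is the sum of the Lie--Poisson structure $\pi_\cc$ and of a family of bivectors on $so(2n+1,1)$, parametrized by $\cc$ and invariant under the adjoint group $C$ of $\cc$. The basic cochains are the $C$-invariant families of basic cochains on $so(2n+1,1)$. The Schouten bracket of $\pi_\cc$ with any such invariant family is zero. So we can treat the coordinates of $\cc$ as further parameters, find a primitive, and average it over $C$.

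From now on $\g=so(2n+1,1)$, the parameter is $\eta$, and $\beta$ is a family of basic $2$-cocycles. A tensor is {\it flat} if it is $O(|z|^m)$ for every $m$, together with all its derivatives, uniformly in $\eta$.

\subsection{The formal step.}
The $K$-module $\Lambda^2\pp\simeq\kk$ is absolutely irreducible and nontrivial. Hence $\pi$ vanishes at $z=0$ for every $\eta$. If $n\geq2$, the linear part of the bracket on $\pp\times\pp$ is a multiple of that of $\g$, by a factor close to $1$. If $n=1$, it has the form
$$\{v_i,v_j\}=\sum_k\epsilon_{ijk}\,(c(\eta)\xi_k+b(\eta)v_k),\qquad b(0)=0,$$
and replacing $v$ by $v-\frac12b(\eta)\xi$ removes the second term. After rescaling $v$, we may therefore assume that the linear part is $\pi_0$ for all $\eta$. These changes of coordinates preserve adapted structures and basic cochains.

For $\pi_0$, the basic cochains with homogeneous coefficients of degree $j$ form the complex which computes $H^*(\g,\kk;S^j\g)$. Its second cohomology is zero. For a nontrivial simple summand of $S^j\g$ this follows from the action of the Casimir element, and for a trivial one from $(\Lambda^2\pp)^K=0$.

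We can thus solve $d_\pi X=\beta$ degree by degree in $z$. The coefficients obtained are smooth in $\eta$ on a fixed neighbourhood of $0$. Borel's lemma and averaging over $K$ give a basic vector field with this Taylor series. Subtracting its differential, we may assume that {\it $\beta$ is flat}.

\subsection{Near the normal elements.}
Put
$$f(z)=\frac{|[\xi,v]|^2}{|z|^4},\qquad z\neq0 .$$

{\bf Lemma 2.3 :} {\it There are $\delta_0,\eps>0$ and a flat basic vector field $X$ on $\{f<\delta_0,\ 0<|z|<\eps,\ |\eta|<\eps\}$ such that $d_\pi X=\beta$.}

{\bf Proof :} Introduce one more parameter by setting
$$\Pi_{\eta,t}(z)=t^{-1}\pi_\eta(tz),\qquad B_{\eta,t}(z)=\beta_\eta(tz),\qquad |z|<5 .$$
The family $\Pi$ is adapted, and $\Pi_{\eta,0}=\pi_0$. The family $B$ is a basic cocycle for $\Pi$, and it vanishes to infinite order at $t=0$.

{\it a) Local primitives.} Let $x=\xi+v\in\Sigma$, with $1\leq|x|\leq2$. Here $\xi$ is a skew-symmetric matrix and $\xi v=0$. There are two cases.
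\begin{itemize}
\item If $v\neq0$, then $\g^x=\R v\oplus so(2n)^\xi$.
\item If $v=0$, then $\dim\ker\xi=2m+1$ with $m<n$, and $\g^x$ is the sum of $so(2m+1,1)$ and of unitary Lie algebras.
\end{itemize}
In both cases $K^x$ is connected, and $\g^x$ is an algebra of the type considered in 2.1, with a smaller $n$. By induction and Proposition 1.3, $\Pi$ has property (H) at $x$. Lemma 1.2 then gives diffeomorphisms $\varphi_{\eta,t}$ near $Kx$ which carry $\pi_0$ to $\Pi_{\eta,t}$.

Let $X_x$ be a basic primitive of $B$ near $Kx\times\{0\}$. We can choose it to vanish to infinite order at $t=0$. To see this, use $\varphi$ to make $\Pi$ independent of $t$. The Taylor coefficients of $X_x$ in $t$ are then basic cocycles. Borel's construction, with cut-off functions of $t$ alone, gives a basic cocycle with the same Taylor series, and we subtract it.

{\it b) Casimir cut-off functions.} We have $\Sigma=K\cdot\hh$, where the Cartan subalgebra $\hh$ is the sum of a line in $\pp$ and of a maximal torus of its centralizer $so(2n)$. The fibres of $P$ on $\hh$ are finite. So the Casimir function $c=|P-P(x)|^2$ of $\pi_0$ vanishes on only finitely many $K$-orbits in $\Sigma$.

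Choose a small $K$-stable open neighbourhood $U$ of $Kx$, contained in $\{\frac12<|z|<4\}$, such that $c>0$ on $\Sigma\cap\partial U$. Put
$$\rho_x=\kappa(c\circ\varphi_{\eta,t}^{-1}),$$
where $\kappa\geq0$ is smooth, $\kappa(0)=1$, and the support of $\kappa$ is so small that $\rho_x$ vanishes near $(\Sigma\cap\partial U)\times\{0\}$. By compactness, $\rho_x$ vanishes near $\partial U\cap\{f\leq\delta_0\}$ when $\delta_0$ and the parameters are small.

We extend $\rho_x$ and $\rho_xX_x$ by zero outside $U$. They are smooth on a neighbourhood of $\{f\leq\delta_0\}$. There $\rho_x$ is a $K$-invariant Casimir function of $\Pi$, so $d_\Pi(\rho_xX_x)=\rho_xB$.

{\it c) Gluing.} Choose finitely many points $x_i$ such that $\rho=\sum\rho_{x_i}$ exceeds $\frac12$ on $\Sigma\cap\{1\leq|z|\leq2\}$ at the parameter $0$. After shrinking $\delta_0$, the same holds on $\{f\leq\delta_0,\ 1\leq|z|\leq2\}$ for small parameters. Put $Z=\sum\rho_{x_i}X_{x_i}$ and, for $j_0$ large,
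$$R(z,\eta)=\sum_{j\geq j_0}\rho(2^jz,\eta,2^{-j}),\qquad
X(z,\eta)=\frac1{R(z,\eta)}\sum_{j\geq j_0}Z(2^jz,\eta,2^{-j}).$$
At each point, at most three terms of each sum are nonzero. Every term of $R$ is a Casimir function of $\pi$, and the corresponding term of the second sum is a primitive of its product with $\beta$. Hence $d_\pi X=\beta$.

For $0<|z|\leq2^{-j_0}$ we have $R>\frac12$, and the derivatives of order $k$ of $R$ are $O(|z|^{-k})$. Since $Z$ vanishes to infinite order at $t=0$, the field $X$ is flat. \qed

\subsection{End of the proof of Theorem 2.1.}
Choose a regular value $\delta$ of $f$ with $0<3\delta<\delta_0$. Multiply the field of Lemma 2.3 by a function of $f$ equal to $1$ for $f\leq2\delta$ and to $0$ for $f\geq3\delta$. The result is smooth, flat and basic on a full neighbourhood of $0$. Subtracting its differential, we may assume that {\it $\beta$ is flat and vanishes on $\{f\leq2\delta\}$}.

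For $b\in\pp$, the quadratic function $(b,[\xi,v])$ has gradient $[b,z]$. So $F(z)=|[\xi,v]|^2$ has gradient $2[[\xi,v],z]$. Let $\theta_0=\pm[\xi,v]/|z|^2$, viewed as a $1$-form, with the sign for which
$$V_0=\pi_0^\sharp\theta_0=-\frac{\nabla F}{2|z|^2}.$$
Euler's identity gives
$$V_0(\log|z|)=-2f,\qquad V_0(f)=-\tfrac12|z|^2|\nabla f|^2 .$$

Let $\theta=\psi(f)\theta_0$, where $\psi\geq0$ vanishes for $f\leq\delta/2$ and equals $1$ for $f\geq\delta$. Put $V=\pi^\sharp\theta$. We have $\pi-\pi_0=O(|z|^2)$ uniformly in $\eta$. Hence, on a small punctured ball,
\begin{align*}
V(\log|z|)&\leq0 &&\text{everywhere},\\
V(\log|z|)&\leq-\delta &&\text{on }\{f\geq\delta\},\\
V(f)&<0 &&\text{on }\{f=\delta\}.
\end{align*}
Moreover $|V|=O(|z|)$. So the trajectories $z(s)$ stay in the punctured ball for all $s\geq0$, and they never leave $\{f\leq\delta\}$ once they enter it. For given $z$ and $s$ there are thus two possibilities:
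\begin{equation}
\beta\text{ vanishes near }z(s),\qquad\text{or}\qquad |z(s)|\leq e^{-\delta s}|z| .
\end{equation}

Use the coordinates $(\log|z|,\,z/|z|,\,\eta)$ and the frame $(db_i)$ of $A$ given by a basis of $\g$. The coefficients $\theta_i$ of $\theta$ are homogeneous of degree $0$, and $\pi$ vanishes at the origin. Therefore $V$ and the sections
$$[\theta,db]=\sum_i\theta_i\,d\{b_i,b\}-\sum_i\{b,\theta_i\}\,db_i$$
are bounded in these coordinates, together with all their derivatives. By Gronwall's inequality, the derivatives of order at most $k$ of the flow of $V$, and of the matrix of $\Phi_s$, are $O(e^{C_ks})$ for some constant $C_k$.

Combine this with (2) and the flatness of $\beta$. For every $m$, the derivatives of order at most $k$ of $\Phi_s^*\beta$ and of $\Phi_s^*(\iota_\theta\beta)$ are
$$O\big(e^{(C'_k-m\delta)s}\,|z|^m\big),$$
where $C'_k$ does not depend on $m$. Hence $\Phi_s^*\beta$ tends to $0$, and
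$$X=-\int_0^\infty\Phi_s^*(\iota_\theta\beta)\,ds$$
converges with all its derivatives. It is flat, so it extends smoothly to $z=0$. It is basic because $\theta$ is $K$-invariant. By (1), $d_\pi X=\beta$. This proves Theorem 2.1. \qed

\section{\bf The other reductive algebras.}

\subsection{}
We now put the centre of $\g$ in $\pp$, so that it counts in the real rank. Real rank $0$ is Conn's theorem. In real rank $1$, $\g=\uu\oplus\mathfrak s$, where $\uu$ is compact semi-simple and $\mathfrak s$ is one of
$$so(m,1),\quad su(m,1),\quad sp(m,1)\quad(m\geq1),\qquad f_{4(-20)} .$$
We must construct a non-linearizable structure in each case not covered by Corollary 2.2.

Let $x\in\Sigma$ be nonzero. We use two classical facts.
\begin{itemize}
\item The orbit $Gx$ retracts by deformation onto $Kx$ ([MO]).
\item There are a neighbourhood $D$ of $P(x)$ and a smooth $G$-equivariant retraction $r$ of $P^{-1}(D)$ onto a finite union of closed orbits, one of which is $Gx$. The fibre $r^{-1}(x)$ is an open neighbourhood of $x$ in $x+\g^x$.
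\end{itemize}
The second fact is Luna's slice theorem ([LU]) for the complexification, restricted to real points.

Let $\chi$ be a smooth function of $P$, equal to $1$ at $x$ and compactly supported in $D\setminus\{0\}$. Replace it by zero outside $r^{-1}(Gx)$. It remains a smooth Casimir function on $\g$, and its support avoids $0$.

{\bf Lemma 3.1 :} {\it Let $\pi^\eps$ be Poisson structures, defined on any given ball for $\eps$ small, equal to $\pi_0$ outside $\supp\chi$, and tending to $\pi_0$ in the $C^\infty$ topology. There are sequences $t_j\to0$ and $\eps_j>0$, and a Poisson structure $\pi$ on the unit ball, such that $\pi-\pi_0$ is flat at $0$ and
$$t_j^{-1}\pi(t_jz)=\pi^{\eps_j}(z)\qquad\text{for }z\in\supp\chi,\ |z|<1/t_j .$$}

{\bf Proof :} The $P_i$ are homogeneous, so the closed sets $t_j\supp\chi$ are pairwise disjoint if $t_j$ decreases fast enough. Put
$$\pi(z)=\pi_0(z)+\sum_j t_j\,(\pi^{\eps_j}-\pi_0)(z/t_j),$$
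with $\eps_j$ so small that the $j$-th term has $C^j$ norm at most $2^{-j}$ on the unit ball. The partial sums are Poisson and agree with $\pi_0$ near $0$. The series converges with all its derivatives. \qed

\subsection{}
We first treat the cases which were open.

{\bf Theorem 3.2 :} {\it If $\mathfrak s$ is $so(2m,1)$ with $m\geq2$, $sp(m,1)$, or $f_{4(-20)}$, then $\g=\uu\oplus\mathfrak s$ is degenerate.}

{\bf Proof :} In these cases $\kk$ is semi-simple and contains a Cartan subalgebra $\te$ of $\g$. Let $\alpha$ be a noncompact root and $\mathfrak z=\ker\alpha\subset\te$. Choose $x\in\mathfrak z$ on which no root other than $\pm\alpha$ vanishes. Then
$$\el=\g^x=\mathfrak z\oplus sl_2(\R),\qquad Kx=K/T,$$
where $T$ is the maximal torus. For $y\in\te$, let $\omega_y$ be the invariant closed $2$-form on $K/T$ defined by $(y,[\cdot,\cdot])$. Since $K$ is semi-simple, $y\mapsto[\omega_y]$ is an isomorphism from $\te$ onto $H^2(K/T,\R)$.

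Fix $y\in\te\setminus\mathfrak z$, and a closed $2$-form $\sigma$ on $Gx$ which restricts to $\omega_y$ on $Kx$. The form $B=\chi\,r^*\sigma$ is smooth on $\g$, and its restriction to each orbit is closed. On any given ball and for $\eps$ small, the formula
$$(\pi^\eps)^\sharp=\pi_0^\sharp\,(1+\eps B^\flat\pi_0^\sharp)^{-1}$$
defines a smooth bivector. It has the same leaves as $\pi_0$, and their symplectic forms are increased by $\eps B$ (this fixes the sign convention for $B^\flat$). These forms are closed, so $\pi^\eps$ is Poisson. Let $\pi$ be the structure given by Lemma 3.1.

Suppose that a germ of diffeomorphism $\varphi$ at $0$ carries $\pi$ to $\pi_0$. Its differential at $0$ preserves $\pi_0$, so we may assume that this differential is the identity. The maps $\varphi_j(z)=\varphi(t_jz)/t_j$ then tend to the identity on compact sets, and they carry $t_j^{-1}\pi(t_j\,\cdot)$ to $\pi_0$.

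For $j$ large, $\varphi_j(Kx)$ lies in one adjoint orbit. This orbit has the same dimension as $Gx$ and passes close to $x$, so it contains a point $x+\zeta$ with $\zeta\in\el$ small. The centralizer of that point is $\el^\zeta$. The equality of dimensions therefore forces $\zeta\in\mathfrak z$.

The retraction $r$ identifies $G(x+\zeta)$ with $Gx$, and $r\circ\varphi_j$ is close to the inclusion on $Kx$. So $\varphi_j:Kx\to G(x+\zeta)$ is homotopic to the map $kx\mapsto k(x+\zeta)$. Pulling back the symplectic class by both maps, we get
$$[\omega_x]+\eps_j[\omega_y]=[\omega_{x+\zeta}] .$$
Thus $\eps_jy=\zeta\in\mathfrak z$, which contradicts the choice of $y$. \qed

\subsection{}
The remaining cases are known ([WE 1], [WE 2], [DU-ZU]). We recall the arguments in a form which allows compact and central summands.

{\bf Proposition 3.3 :} {\it If $\g$ has real rank at least $2$, or if $\g=\uu\oplus su(m,1)$ with $m\geq1$, then $\g$ is degenerate.}

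{\bf Proof :} Set aside $\uu\oplus su(1,1)$ for the moment. Take $x$ regular and nonzero in a maximally split Cartan subalgebra $\hh=\te_0\oplus\mathfrak a$, with $\te_0\subset\kk$ and $\mathfrak a\subset\pp$. Then $r^{-1}(Gx)$ is the product of $Gx$ and of an open subset of $\hh$. The leaf over $y\in\hh$ carries the invariant form $\omega_y$ defined by $(y,[\cdot,\cdot])$.

If $y\in\mathfrak a$, then $\omega_y$ vanishes on $Kx$, so it is exact. It is also exact if $y$ is the projection on $\te_0$ of a central element $y'$ of $\kk$, since $(y-y',\cdot)$ defines an invariant primitive on $Kx$, up to sign. For $su(m,1)$ with $m\geq2$, this projection is not zero. So in each case there is a basis $(y_i)$ of $\hh$ with $\omega_{y_1}=d\gamma_1$ and $\omega_{y_2}=d\gamma_2$.

Let $(\nu_i)$ be the dual coordinates. For fixed $\nu_3,\nu_4,\dots$, consider the closed form
$$\Omega=d(\nu_1\gamma_1+\nu_2\gamma_2)+\sum_{i\geq3}\nu_i\,\omega_{y_i}.$$
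Let $Z_1,Z_2$ be the lifts of $\partial_{\nu_1},\partial_{\nu_2}$ which are $\Omega$-orthogonal to the leaves. Where $\chi\neq0$, the inverse of the closed form $\Omega+(\eps\chi)^{-1}d\nu_1\wedge d\nu_2$ is
$$\pi^\eps=\pi_0\pm\frac{\eps\chi}{1+\eps\chi\,\Omega(Z_1,Z_2)}\,Z_1\wedge Z_2 .$$
This extends smoothly by $\pi_0$ where $\chi=0$, and it is Poisson by continuity. Lemma 3.1 gives a structure whose rank at the points $t_jx$ exceeds the maximal rank of $\pi_0$. It is not linearizable.

Finally, on $su(1,1)\simeq so(2,1)=\R^3$, Poisson structures correspond to integrable $1$-forms. The linear one corresponds to $dq$, where $q=z_1^2+z_2^2-z_3^2$. Take instead $dq+\gamma(q)\,d\vartheta$, where $\vartheta$ is the polar angle and the smooth function $\gamma$ is zero for $q\leq0$ and positive for $q>0$. The leaves in $\{q>0\}$ spiral towards the cone, so every Casimir germ is constant there. For the product with $\uu$, there are then at most $\operatorname{rank}\uu$ independent Casimir functions on $\{q>0\}$. The linear structure has one more on a dense open set. \qed

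Conn's theorem, Corollary 2.2, Theorem 3.2 and Proposition 3.3 together prove the main theorem.

\section{\bf Nilpotent orbits: Sabourin's conjecture.}

\subsection{}
Let $(h,e,f)$ be an $sl_2$-triple in $\g=sl(V)$, $V=\C^n$. We grade $V$ and $\g$ by the eigenvalues of $h$. As in [SA], 3.1, the orbit of $e$ is {\it conormal} if $\g^e$ has a complement which is an $\ad h$-stable subalgebra. The corresponding transverse structure then has degree at most $2$ ([OH]).

Let $p=p_1\geq\dots\geq p_s$ be the partition of $e$. Sabourin proved that the orbit is conormal when $p_1-p_s\leq1$, and conjectured the converse. Without the condition of stability, D.~Panyushev has found many other orbits with a complementary subalgebra, for instance $(m+1,m-1)$ and $(m+2,m-1)$ ([PA]). We do not treat that wider problem.

{\bf Theorem 4.1 :} {\it The orbit of $e$ is conormal if and only if $p_1-p_s\leq2$.}

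\subsection{Proof of Theorem 4.1 : sufficiency.}
It is enough to find a graded subalgebra complementary to $gl(V)^e$ in $gl(V)$, and to project it on $sl(V)$ along the scalars.

Let $E_0,E_1,E_2$ be the spaces of lowest weight vectors of the blocks of sizes $p,p-1,p-2$, and $a,b,c$ their dimensions. Choose $\phi:E_2\to E_0$ of maximal rank. There is a subalgebra $\mathfrak r$ of $gl(E_0)\oplus gl(E_2)$ on which $(\alpha,\gamma)\mapsto\alpha\phi-\phi\gamma$ is a bijection onto $\Hom(E_2,E_0)$. If $\phi$ is injective, take the $\alpha$ which vanish on a fixed complement of its image. Otherwise, take the $\gamma$ with values in a fixed complement of its kernel.

The graded subspace
$$W=E_0\oplus E_1\oplus\{u+e\phi(u):u\in E_2\}\simeq E_0\oplus E_1\oplus E_2$$
generates $V$ under $e$. Let $\qq$ consist of the endomorphisms which preserve $W$ and whose restriction lies in $gl(W)_{<0}\oplus\mathfrak r$. It is a graded subalgebra, of codimension
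$$ns-(ab+bc+2ac)=\sum_{i,j}\min(p_i,p_j)=\dim gl(V)^e .$$

Let $y\in\qq$ be homogeneous and commute with $e$; its degree is then at least $0$. If the degree is positive, $y$ vanishes on $W$. If it is zero, $y$ preserves each $E_i$. It acts by $0$ on $E_1$ and by some $(\alpha,\gamma)\in\mathfrak r$ on $E_0\oplus E_2$. Since it preserves $W$, we have $\alpha\phi=\phi\gamma$, so $\alpha=\gamma=0$. In both cases $y=0$.

\subsection{Proof of Theorem 4.1 : necessity.}
Suppose that $p_s\leq p-3$ and that $\qq$ is a graded complementary subalgebra. It contains $\g_{<0}$. Take a composition series $0=W_0\subset\dots\subset W_k=V$ under $\qq+\C h$. Each $W_i$ is graded, and if it meets $V(j)$ nontrivially it contains every $V(j')$ with $j'<j$.

We can therefore choose a nonzero $v\in W_1\cap V(1-p)$, and a nonzero linear form $\xi$, supported on $V(p-1)$, which vanishes on $W_{k-1}$. The element
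$$[e,v\otimes\xi]=ev\otimes\xi-v\otimes(\xi\circ e)$$
is nonzero and orthogonal to $\g^e$, so it is not orthogonal to $\qq$. Hence either $ev\notin W_{k-1}$, or $\xi\circ e$ does not vanish on $W_1$. Passing to $V^*$ exchanges the two cases, so we assume the first. Then $W=W_{k-1}$ lies in degrees at most $3-p$.

The image of $\qq+\C h$ in $gl(V/W)$ is irreducible, so the trace form on it is nondegenerate. This image contains all elements of negative degree, and hence all those of positive degree. The grading of $V/W$ is not trivial, so it contains $sl(V/W)$.

The ideal $I=\{y\in\qq:yW=0\}$ contains all the maps of negative degree which vanish on $W$. Its image therefore also contains $sl(V/W)$. For $u\in W$ we have $u\otimes\xi\in I$, and $[y,u\otimes\xi]=-u\otimes(\xi\circ y)$ for $y\in I$. Thus $I$ contains $\Hom(V/W,W)$. It follows that $\qq$ contains every traceless endomorphism which vanishes on $W$.

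Now take a nonzero $w\in V(p-1)$, and a nonzero linear form $\zeta$, supported on $V(1-p_s)$, with $\zeta\circ e=0$. Since $1-p_s\geq4-p$, the form $\zeta$ vanishes on $W$. So $w\otimes\zeta$ is a nonzero element of $\qq\cap\g^e$, a contradiction. \qed

\bigskip
{\bf References.}

{\bf [BLM] : H.~Bursztyn, H.~Lima, E.~Meinrenken.} {\it Splitting theorems for Poisson and related structures.} J. reine angew. Math. {\bf 754} (2019), 281--312.

{\bf [CO 1] : J.~Conn.} {\it Normal forms for analytic Poisson structures.} Ann. of Math. {\bf 119} (1984), 577--601.

{\bf [CO 2] : J.~Conn.} {\it Normal forms for smooth Poisson structures.} Ann. of Math. {\bf 121} (1985), 565--593.

{\bf [CR-FE] : M.~Crainic, R.L.~Fernandes.} {\it A geometric approach to Conn's linearization theorem.} Ann. of Math. {\bf 173} (2011), 1121--1139.

{\bf [CU-RO] : R.~Cushman, M.~Roberts.} {\it Poisson structures transverse to coadjoint orbits.} Bull. Sci. Math. {\bf 126} (2002), 525--534.

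{\bf [DU-ZU] : J.-P.~Dufour, N.T.~Zung.} {\it Poisson structures and their normal forms.} Progress in Math. {\bf 242}, Birkh\"auser, 2005.

{\bf [LU] : D.~Luna.} {\it Slices \'etales.} M\'em. Soc. Math. France {\bf 33} (1973), 81--105.

{\bf [MA-ZE] : I.~M\u{a}rcu\c{t}, F.~Zeiser.} {\it The Poisson linearization problem for $sl_2(\C)$.} Parts I and II, arXiv preprints (2022).

{\bf [MO] : G.D.~Mostow.} {\it Some new decomposition theorems for semi-simple groups.} Mem. Amer. Math. Soc. {\bf 14} (1955), 31--54.

{\bf [MO-ZU] : Ph.~Monnier, N.T.~Zung.} {\it Levi decomposition for smooth Poisson structures.} J. Differential Geom. {\bf 68} (2004), 347--395.

{\bf [OH] : Y.-G.~Oh.} {\it Some remarks on the transverse Poisson structures of coadjoint orbits.} Lett. Math. Phys. {\bf 12} (1986), 87--91.

{\bf [PA] : D.~Panyushev.} {\it The index of subalgebras and strange coadjoint orbits.} arXiv:2605.28796.

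{\bf [SA] : H.~Sabourin.} {\it Sur la structure transverse \`a une orbite nilpotente adjointe.} arXiv:math/0311118.

{\bf [WE 1] : A.~Weinstein.} {\it The local structure of Poisson manifolds.} J. Differential Geom. {\bf 18} (1983), 523--557.

{\bf [WE 2] : A.~Weinstein.} {\it Poisson geometry of the principal series and nonlinearizable structures.} J. Differential Geom. {\bf 25} (1987), 55--73.

\end{document}
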